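\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Hy}{\mathbf H}
\newcommand{\He}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Quasi-isometric embeddings]{Quasi-isometric embeddings of symmetric spaces: complex hyperbolic targets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\ge2$ we determine which rank one symmetric spaces embed quasi-isometrically into complex hyperbolic $n$-space. Apart from the space itself, they are exactly those of smaller dimension and smaller conformal dimension at infinity. In particular, real hyperbolic space of dimension $2n-1$ embeds, although the largest totally geodesic one has dimension $n$. We deduce a classification of the symmetric spaces that embed into a product of complex hyperbolic spaces of the same rank. The embeddings come from snowflake embeddings of Carnot groups into Heisenberg groups.
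\end{abstract}
\maketitle

\section{Introduction}

Quasi-isometries between symmetric spaces of non-compact type are well understood. Much less is known about which of these spaces fit inside which others at large scale. We start with the definition.

\begin{definition}
A map $f:X\to Y$ between metric spaces is a {\em quasi-isometric embedding} if for some $C\ge1$ and all $x,x'\in X$,
\[C^{-1}d(x,x')-C\le d(f(x),f(x'))\le C\,d(x,x')+C.\]
It is a {\em snowflake embedding} of exponent $\alpha>0$ if for some $C\ge 1$ and all $x,x'\in X$,
\[C^{-1}d(x,x')^\alpha\le d(f(x),f(x'))\le C\,d(x,x')^\alpha .\]
\end{definition}

Fisher and Whyte \cite{FW} proved rigidity theorems for quasi-isometric embeddings between spaces of the same rank, when the rank is at least two. Nguyen \cite{Ng} showed that such an embedding splits into embeddings into the irreducible factors of the target. These results say nothing further about the rank one factors. There rigidity fails, and Fisher and Whyte raise the problem of deciding when an embedding exists at all. In this paper we solve that problem for all complex hyperbolic targets.

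The rank one spaces are the hyperbolic spaces $X=\Hy^m_{\mathbb K}$, where $\mathbb K=\RR,\CC,\mathbb H$ and $m\ge2$, or $\mathbb K=\mathbb O$ and $m=2$. We put
\[Q(X)=\dim X+\dim_\RR\mathbb K-2 .\]
This is the conformal dimension of the boundary of $X$ \cite{P1}.

\begin{theorem}\label{main}
Let $X$ be a rank one symmetric space of non-compact type and let $Y=\Hy^n_\CC$, $n\ge 2$. Then $X$ embeds quasi-isometrically into $Y$ if and only if either $X=Y$ up to scale, or
\[\dim X<\dim Y\quad\text{and}\quad Q(X)<Q(Y).\]
Explicitly,
\begin{enumerate}
\item $\Hy^m_\RR$ embeds if and only if $m\le 2n-1$,
\item $\Hy^m_\CC$ embeds if and only if $m\le n$,
\item $\Hy^m_{\mathbb H}$ embeds if and only if $2m+2\le n$,
\item $\Hy^2_{\mathbb O}$ embeds if and only if $12\le n$.
\end{enumerate}
When an embedding exists, there is one that multiplies distances by a constant, up to a bounded additive error.
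\end{theorem}

The conditions are necessary for standard reasons, and the content of the theorem is that they are sufficient. Totally geodesic embeddings give (1) only for $m\le n$, and the $AN$-maps of \cite{FW} do no better. The theorem reaches codimension one in every dimension.

The boundary of a rank one space, with a point removed, is a Carnot group. For $\Hy^{k+1}_\CC$ it is the Heisenberg group $\He_k$, of dimension $2k+1$ and homogeneous dimension $2k+2$. Theorem \ref{main} is reduced to the following statement about Carnot--Carath\'eodory distances.

\begin{theorem}\label{snow}
Every Carnot group of homogeneous dimension at most $2k$ admits a snowflake embedding into $\He_k$. In particular, $\RR^{2k}$ does.
\end{theorem}

Together with Nguyen's splitting theorem, Theorem \ref{main} also settles the existence problem in equal rank for products of complex hyperbolic spaces.

\begin{corollary}\label{products}
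Let $Y=\Hy^{n_1}_\CC\times\dots\times\Hy^{n_r}_\CC$ with all $n_i\ge2$, and let $X$ be a symmetric space of non-compact type of rank $r$. Then $X$ embeds quasi-isometrically into $Y$ if and only if $X$ can be written as a product $X_1\times\dots\times X_r$ of rank one spaces such that each pair $(X_i,\Hy^{n_i}_\CC)$ satisfies the condition of Theorem \ref{main}.
\end{corollary}

The proof of Theorem \ref{snow} has two independent parts. First, we replace a dilation of $\He_k$, which is far from conformal, by a diffeomorphism $T$ at a bounded distance from it with $\|DT\|^{2k}<\Jac T$. Second, we show that this inequality leaves enough room to fold a hypersurface at every scale while keeping it embedded. The first part relies on the contact structure, and we do not know the answer to the following question.

\begin{question}
Is the criterion of Theorem \ref{main} valid when $Y$ is a quaternionic or octonionic hyperbolic space?
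\end{question}

We now recall earlier work. Mostow \cite{Mo} showed that quasi-isometric rank one spaces are homothetic. Pansu introduced the conformal dimension \cite{P1} and proved the rigidity of quasi-isometries in the quaternionic and octonionic cases \cite{P2}. Using Assouad's theorem \cite{As}, Bonk and Schramm \cite{BS} showed that every rank one space embeds into $\Hy^n_\RR$, and hence into $\Hy^n_\CC$, for large $n$. The dimension and distortion in Assouad's theorem were studied by Naor--Neiman \cite{NN}, Tao \cite{Ta} and Ryoo \cite{Ry}. David and Toro \cite{DT} constructed snowflake embeddings of $\RR^n$ into $\RR^{n+1}$. Exotic embeddings into higher rank targets appear in \cite{BF,FW,Ng,BN}. We know of no published quasi-isometric embedding of $\Hy^m_\RR$ into $\Hy^n_\CC$ with $m>n\ge2$.

Theorem \ref{snow} is also related to H\"older maps into Heisenberg groups, studied by Gromov \cite{Gr} and in \cite{LZ,Sc}; see Remark \ref{final}. Wenger and Young \cite{WY} used self-similarity to build such maps with large exponents, without requiring injectivity. Antonelli and Young \cite{AY} found vertical curves in $\He_1$ of dimension less than two, a phenomenon close to the one used in Section \ref{gainsec}. Our tools include the spirals and corrugations of Nash \cite{Na} and Kuiper \cite{Ku}, Gray's stability theorem, and Shub's conjugacy for expanding maps \cite{Sh}. Section \ref{horsec} is in the spirit of Gromov's $h$-principle for subcritical isotropic submanifolds \cite{PDR}.

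The map $T$ is constructed in Section \ref{expanding}. Section \ref{folding} shows how to fold a hypersurface with almost no loss of volume. In Section \ref{iteration} we iterate the folding and prove Theorem \ref{snow}. The last section contains the proofs of Theorem \ref{main} and Corollary \ref{products}.

\section{Expanding maps of Heisenberg groups}\label{expanding}

On each Carnot group we fix a left-invariant Riemannian metric for which the layers are orthogonal. We write $d$ for its distance, $d_c$ for the Carnot--Carath\'eodory distance, and $\delta_\lambda$ for the dilations. We have $d\le d_c$. Both distances are proper and left-invariant and define the usual topology, so one is bounded, or small, exactly when the other is.

We write all tensors and derivatives in left-invariant frames. A function or tensor is {\em bounded} if its coefficients and each of their iterated left-invariant derivatives are bounded. A plane field is bounded if the orthogonal projection onto it is. A Riemannian metric is bounded if it and its inverse are, and a diffeomorphism $\psi$ is bounded if $D\psi$ and $(D\psi)^{-1}$ are. A family is {\em uniformly bounded} if the same bounds hold for all its members. To {\em color} a cover means to divide it into finitely many subfamilies of pairwise disjoint sets.

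\begin{definition}
A {\em perturbed dilation} of ratio $\lambda$ is a bounded diffeomorphism $T$ with $\sup_p d(Tp,\delta_\lambda p)<\infty$.
\end{definition}

A composition of perturbed dilations is a perturbed dilation, and the ratios multiply. This section is devoted to the following theorem.

\begin{theorem}\label{Tthm}
For every $k\ge1$, the group $\He_k$ has a perturbed dilation $T$ of ratio greater than one such that $(\sup\|DT\|)^{2k}<\inf\Jac T$.
\end{theorem}

The dilation $\delta_\lambda$ has Jacobian $\lambda^{2k+2}$. It stretches the vertical direction by $\lambda^2$ and the horizontal directions by $\lambda$. Between two dilations we insert a diffeomorphism which makes the direction that has just been stretched horizontal, and keeps the earlier such directions horizontal. In this way $k$ directions take turns at being vertical. After $k$ dilations the norm is about $\lambda^{k+1}$ and the Jacobian is about $\lambda^{2k(k+1)}$. This gives the inequality up to a constant, and a second construction overcomes the constant.

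We write $\He=\He_k=\CC^k\times\RR$, with coordinates $\zeta_j=x_j+iy_j$ and $z$. Let $\omega=\sum dx_j\wedge dy_j$. The product and the contact form are
\[(\zeta,z)(\zeta',z')=(\zeta+\zeta',z+z'-\tfrac12\omega(\zeta,\zeta')),\qquad \theta=dz+\tfrac12\omega(\zeta,d\zeta).\]
The orthonormal left-invariant frame is $X_j=\partial_{x_j}+\frac12y_j\partial_z$, $Y_j=\partial_{y_j}-\frac12x_j\partial_z$, $Z=\partial_z$, and $[X_j,Y_j]=-Z$. We identify the horizontal bundle $\ker\theta$ with $\CC^k$ by $d\zeta$. For a map $\psi(p)=p\cdot(u(p),g(p))$, a direct computation gives
\begin{equation}\label{pull}
\psi^*d\zeta=d\zeta+du,\qquad \psi^*\theta=\theta+dg+\omega(u,d\zeta)+\tfrac12\omega(u,du).
\end{equation}

\subsection{Making a plane field horizontal}\label{horsec}
Let $\pi_j:T\He\to\CC^j$ consist of the first $j$ components of $d\zeta$. For a real subspace $I\subset\CC^j$, let $\pi_j^I$ be $\pi_j$ followed by the orthogonal projection onto $I^\perp\subset\CC^j$. We begin with a local statement.

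\begin{lemma}\label{local}
Let $1\le j<k$. Let $I\subset\CC^{j-1}$ be Lagrangian, let $\ell$ be a real line in the $j$-th factor $\CC$, and put $I'=I\oplus\ell$. Let $F$ be a plane field of rank $j$ on a ball $B$ such that $\pi_j^{I'}$ is injective on $F$. Given $\chi\in C_c^\infty(B)$ and $\eps>0$, there is a diffeomorphism $\psi$ supported in $B$ such that
\[\psi^*\theta=(1-\chi)\theta\ \text{ on }F,\qquad d(\psi p,p)\le\eps,\qquad\|\pi^I_j\circ D\psi-\pi^I_j\|\le\eps .\]
The bounds on $\psi$ depend only on $\eps$, on the radius of $B$, on the distance from the support of $\chi$ to $\partial B$, and on bounds for $\chi$, $F$ and $(\pi_j^{I'}|_F)^{-1}$.
\end{lemma}

\begin{proof}
After a unitary change of coordinates, $I$ is spanned by $Y_1,\dots,Y_{j-1}$ and $\ell$ by $Y_j$. Then $dx_1,\dots,dx_j$ is a coframe of $F$. So are the differentials of the $j$ functions $\phi=x_j$ and $\phi=x_j+x_i$, $i<j$. Thus on $F$ the form $\chi\theta$ is a sum of $j$ terms $c\,d\phi$ with $c\in C^\infty_c(B)$. We construct a diffeomorphism that preserves $x=(x_1,\dots,x_j)$, satisfies the two estimates, and has $\psi^*\theta=\theta-c\,d\phi$ on $F$. This suffices, since we can then push forward $F$ and the remaining coefficients, and repeat with a smaller $\eps$.

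Choose $b\in C^\infty_c(B)$ equal to $1$ near the support of $c$. For small $a>0$ put $\tau=\phi/a^2$. We say that a function or form has {\em order $a^r$} if it is $a^r$ times a smooth expression in $(p,\tau,a)$, periodic in $\tau$ and supported in the support of $b$. Define a map into the last factor of $\CC^k$ by
\[u=\sqrt2\,a\,(b\cos\tau-ic\sin\tau).\]
Then $\omega(u,d\zeta)+\frac12\omega(u,du)=-c\,d\phi+\beta$, where
\[\beta=\omega(u,d\zeta)-a^2\cos\tau\sin\tau\,dc\]
has order $a$ and mean zero in $\tau$.

Let $V$ be the section of $F$ with $dx_j(V)=1$ and $dx_i(V)=0$ for $i<j$, so that $d\phi(V)=1$. Let $g$ be the function of order $a^3$ and mean zero in $\tau$ with $a^{-2}\partial_\tau g=-\beta(V)$. Then $\beta+dg$ has order $a$, while $(\beta+dg)(V)$ has order $a^3$. Write $\beta+dg=\sum_{i\le j}w_i\,dx_i$ on $F$ and put $w=\sum w_iY_i\in I'$. The $w_i$ have order $a$, and $w_j$ has order $a^3$. We set
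\[\psi(p)=p\cdot(u+w,g).\]
We have $\omega(w,d\zeta)=-\sum w_i\,dx_i$. Moreover $I'$ is isotropic, and it is $\omega$-orthogonal to the last factor because $j<k$. Hence \eqref{pull} gives $\psi^*\theta=\theta-c\,d\phi$ on $F$.

The map $\psi$ preserves each level set of $x$. On such a level set $\tau$ is constant, so there $\psi$ is $O(a)$-close to the identity in $C^1$. Therefore $\psi$ is a diffeomorphism for small $a$. Finally, $\pi^I_j=(dx_1,\dots,dx_j,dy_j)$ is changed only by $dw_j=O(a)$.
\end{proof}

A {\em $j$-pair} $(E,I)$ consists of a plane field $E$ of rank $j$ on $\He$ and a smooth field of Lagrangian subspaces $I(p)\subset\CC^j$, such that $\pi_j^{I(p)}$ is injective on $E_p$ for all $p$. It is bounded if $E$, $I$ and $(\pi_j^I|_E)^{-1}$ are, and horizontal if $E\subset\ker\theta$. The families below are indexed by all sufficiently large $\lambda$.

\begin{proposition}\label{exact}
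Let $1\le j<k$ and let $(E_\lambda,I_\lambda)$ be a uniformly bounded family of horizontal $(j-1)$-pairs. There is a uniformly bounded family of diffeomorphisms $\psi_\lambda$, at finite distance from the identity, such that the plane fields
\[\psi_{\lambda*}(\delta_{\lambda*}E_\lambda\oplus\RR Z)\]
belong to a uniformly bounded family of horizontal $j$-pairs.
\end{proposition}

\begin{proof}
We first find a bounded function $v:\He\to\CC$ with $|Zv|\ge1$. The quotient of $\He$ by a lattice is a compact circle bundle whose fibers are the orbits of $Z$. It carries a real function $\beta$ that is non-constant on every fiber: take a sum of locally supported functions with distinct frequencies along the fibers. After multiplying $\beta$ by a large constant, $e^{i\beta}$ maps every fiber onto the unit circle. On each fiber the function $\eta\mapsto\int\exp\langle\eta,e^{i\beta}\rangle\,dz$ of $\eta\in\CC$ is then proper, with positive definite Hessian. Its minimum point $\eta$ depends smoothly on the fiber. The function $\exp\langle\eta,e^{i\beta}\rangle\, e^{i\beta}$ vanishes nowhere and has mean zero on every fiber. We take for $v$ a multiple of its fiberwise primitive of mean zero.

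Let $\psi_0(p)=p\cdot(\eps_0v(p),0)$, where $v$ takes values in the $j$-th factor of $\CC^k$. For small $\eps_0$ this is a bounded diffeomorphism, by \eqref{pull}. Put
\[F=\psi_{0*}(\delta_{\lambda*}E_\lambda\oplus\RR Z),\qquad I=I_\lambda\circ\delta_\lambda^{-1}\circ\psi_0^{-1},\qquad I'=I\oplus\RR\, i\,\pi_j(\psi_{0*}Z).\]
The map $\psi_0$ does not change $\pi_{j-1}$. The vector $\pi_j(\psi_{0*}Z)$ lies in the $j$-th factor and has length at least $\eps_0$. Hence the $(F,I')$ form a uniformly bounded family of $j$-pairs. Note that $dI=O(1/\lambda)$.

Choose $r$ so small that for every ball $B=B(q,r)$ the constant projection $\pi_j^{I'(q)}$ is uniformly injective on $F$ over $4B$. Cover $\He$ by such balls and color the balls $3B$. We treat the colors in turn. Fix a small $\eps<r$, and suppose that the colors treated so far have produced uniformly bounded diffeomorphisms $\Psi$ with
\begin{equation}\label{keep}
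d(\Psi p,p)\le\eps,\qquad\|\pi_j^{I(p)}\circ D_p\Psi-\pi_j^{I(p)}\|\le\eps\qquad\text{for all }p.
\end{equation}
On $4B$ we have $I(p)=I(q)+O(1/\lambda)$, and $\pi_j^{I'(q)}$ factors through $\pi_j^{I(q)}$. So for large $\lambda$ the projection $\pi_j^{I'(q)}$ is uniformly injective on $\Psi_*F$ over $3B$. We apply Lemma \ref{local} to $\Psi_*F$, with the constant subspaces $I(q)\subset I'(q)$, in all the balls $3B$ of the next color. We take $\chi=1$ on $2B$. If the error in the lemma is chosen small enough, and then $\lambda$ is large, the two quantities in \eqref{keep} increase by as little as we wish. Thus \eqref{keep} can be maintained through all the colors.

If $p\in B$, the image of $F_p$ becomes horizontal when $B$ is treated. It stays horizontal afterwards, because each later step multiplies $\theta|_F$ by a function. So the final $\Psi_*F$ is horizontal. By \eqref{keep}, the $(\Psi_*F,I'\circ\Psi^{-1})$ are uniformly bounded $j$-pairs. We take $\psi_\lambda=\Psi\circ\psi_0$.
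\end{proof}

\subsection{Shortening the vertical direction}\label{gainsec}
Lemma \ref{local} needs a spare factor of $\CC^k$, so it is not available for $j=k$. In that case we only reduce the vertical component slightly, but at an even smaller cost.

\begin{proposition}\label{gain}
For every $\eps>0$ there is $s\in(0,1)$ with the following property. Let $E_\lambda$ be a uniformly bounded family of horizontal plane fields of rank $k-1$ such that $\omega|_{E_\lambda}\to0$ uniformly as $\lambda\to\infty$. Let $E=\delta_{\sigma*}E_\lambda$. For large $\sigma$ and $\lambda$ there are uniformly bounded diffeomorphisms $\varphi$, at finite distance from the identity, such that $\varphi_*E$ is horizontal, $\|D\varphi\|\le2$, and
\[|\theta(D\varphi\, Z)|\le1-s^2/2,\qquad\|D\varphi|_E\|\le1+\eps s^2,\qquad\Jac\varphi\ge1-\eps s^2 .\]
\end{proposition}

\begin{proof}
{\it Step 1: models.} Let $E_0$ be the span of $X_1,\dots,X_{k-1}$. An {\em $\eps'$-model} is a finite family of bounded functions $f_\nu:\He\to\CC$, indexed by distinct frequencies $\nu\in[1,2]$, such that for all unit vectors $e\in E_0$,
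\begin{equation}\label{model}
\begin{gathered}
Zf_\nu=-i\nu f_\nu,\qquad(X_k-iY_k)f_\nu=0,\qquad\operatorname{Im}(\bar f_\nu\, ef_\nu)=0,\\
\textstyle\sum_\nu|f_\nu|^2\ge2,\qquad\sum_\nu|ef_\nu|\le\eps'.
\end{gathered}
\end{equation}
To construct one, write $\zeta=(x'+iy',\zeta_k)$. Let $b(x',y')$ be a real bump function equal to $1$ on $[-1,1]^{2k-2}$. The function
\[b(x',y')\exp\big(-\nu|\zeta_k|^2/4-i\nu(z-\tfrac12x'\cdot y')\big)\]
satisfies the first line of \eqref{model}, since the exponential factor is annihilated by $E_0$ and by $X_k-iY_k$. Fix a large integer $M$, and assign distinct frequencies to the cosets of $M\mathbb Z^{2k}$ in $\mathbb Z^{2k}\subset\CC^k$. Let $f_\nu$ be $5$ times the sum of the left translates of this function by $(q,0)$, with $q$ in the corresponding coset. Overlapping translates in one sum have the same bump factor, so the first line still holds. Every $\zeta$ is close to some $q$, and there the corresponding term dominates its sum. This gives $\sum|f_\nu|^2\ge2$. Finally, compose with the automorphism $(x',y')\mapsto(x'/R,Ry')$ for large $R$. This gives the last condition and preserves the others.

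Thus $\eps'$-models exist for every $\eps'>0$ and every set of $M^{2k}$ frequencies. The {\em field} of a model is $U=\sum_\nu(\operatorname{Re}f_\nu\, X_k+\operatorname{Im}f_\nu\, Y_k)$. It has $\dv U=\sum\operatorname{Re}\,(X_k-iY_k)f_\nu=0$.

{\it Step 2: the flow of a model.} Consider finite sums of eigenfunctions of $Z$. On these, let $Z^{-1}$ invert $Z$ on the non-zero frequencies and annihilate the zero frequency. Define
\begin{equation}\label{Wdef}
\begin{gathered}
\beta=\tfrac12\omega(U,dU),\qquad g=-Z^{-1}\beta(Z),\qquad W_1=gZ+\sum_{i<k}\big(X_ig+\beta(X_i)\big)Y_i,\\
h=Z^{-1}\dv W_1,\qquad W=W_1+(Y_kh)X_k-(X_kh)Y_k .
\end{gathered}
\end{equation}
The zero frequency part of $\beta$ is $\frac12\sum\operatorname{Im}(\bar f_\nu\,df_\nu)$. It vanishes on $E_0$, and on $Z$ it equals $-\frac12\sum\nu|f_\nu|^2\le-1$. In particular $\dv W_1$ has no zero frequency part, so $\dv W=\dv W_1-Zh=0$.

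The time one map $\varphi_0$ of $sU+s^2W$ therefore preserves volume. Cartan's formula gives
\[\varphi_0^*\theta=\theta+s\,\omega(U,d\zeta)+s^2\big(dg+\beta+\omega(d\zeta(W)+\tfrac12dU(U),d\zeta)\big)+O(s^3).\]
The vectors $U$ and $dU(U)$ lie in the last factor of $\CC^k$, which is $\omega$-orthogonal to $E_0$. By the choice of $g$ and $W_1$, it follows that
\begin{equation}\label{est1}
0<\varphi_0^*\theta(Z)\le1-s^2+O(s^3),\qquad\varphi_0^*\theta|_{E_0}=O(s^3).
\end{equation}
The second estimate holds with any fixed number of derivatives. The flow preserves $x'$. So for a unit vector $e\in E_0$, the difference $D\varphi_0e-e$ is orthogonal to $e$. This difference is $s\,dU(e)+O(s^2)$, and hence
\begin{equation}\label{est2}
\|D\varphi_0|_{E_0}\|\le1+\eps'^2s^2+O(s^3).
\end{equation}
The implied constants depend only on the frequencies and on the bounds of the model.

{\it Step 3: variable $E$.} We write $o(1)$ for errors that tend to zero uniformly as $\sigma,\lambda\to\infty$. Take a partition of unity $\sum\chi_a^2=1$ by uniformly bounded functions with supports of uniformly bounded diameter, colored with $D=D(k)$ colors. Dilate it by $\sqrt\sigma$. The derivatives of the $\chi_a$ and of $E$ are now $o(1)$. On the support of $\chi_a$, the field $E$ is $o(1)$-close to a constant isotropic plane $A_aE_0$, with $A_a\in\mathrm U(k)$.

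Fix one $(\eps'/D)$-model for each color, with disjoint sets of frequencies. Let $U^a$ be the field of the model of the color of $a$, transported by the automorphism $A_a$. Let $W^{ab}$ be given by \eqref{Wdef}, in the frame transported by $A_a$, with $\frac12\omega(U^a,dU^b)$ in place of $\beta$. Put
\[U=\sum\chi_aU^a,\qquad W=\sum\chi_a\chi_bW^{ab},\]
and let $\varphi_0$ be the time one map of $sU+s^2W$.

The class of model fields and the formulas \eqref{Wdef} are invariant under left translations and under the stabilizer $\mathrm O(k-1)\times\mathrm U(1)$ of $E_0$. When the supports of $\chi_a$ and $\chi_b$ meet, $A_a^{-1}A_b$ is $o(1)$-close to this stabilizer. Also, a combination of $D$ models with parameter $\eps'/D$ and disjoint frequencies, with constant coefficients whose squares sum to $1$, is an $\eps'$-model. So on each unit ball, after a left translation and a unitary rotation, $(E,U,W)$ is $o(1)$-close in every $C^r$ to the triple $(E_0,U,W)$ of an $\eps'$-model. The frequencies of these models lie in a fixed finite set, and their bounds are uniform. Hence \eqref{est1}, \eqref{est2} and $\Jac\varphi_0=1$ hold for $E$, up to errors $o(1)$.

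{\it Step 4: exact horizontality.} Let $\eta$ be the $1$-form equal to $\varphi_0^*\theta$ on $E$ and to zero on $E^\perp$. It is $O(s^3)+o(1)$ in $C^3$, so the forms $\varphi_0^*\theta-\tau\eta$, $0\le\tau\le1$, are contact forms. Gray's theorem \cite[Theorem 2.2.2]{Ge} says that the kernels of a path of contact forms are related by an isotopy. This isotopy is generated by a vector field that is algebraic in the forms and their differentials, and linear in their $\tau$-derivative. Here that field is bounded, hence complete, and it is $O(s^3)+o(1)$ in $C^1$.

We obtain a bounded diffeomorphism $\varphi_1$, within $O(s^3)+o(1)$ of the identity in $C^1$, such that $\varphi_1^*\varphi_0^*\theta$ is proportional to $\varphi_0^*\theta-\eta$. This form vanishes on $E$. The map $\varphi=\varphi_0\circ\varphi_1$ has the required properties if we choose $\eps'^2<\eps/2$, then $s$ small, and then $\sigma$ and $\lambda$ large.
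\end{proof}

\begin{proof}[Proof of Theorem \ref{Tthm}]
Start with the zero plane field $E^0_\lambda$ and apply Proposition \ref{exact} for $j=1,\dots,k-1$. This gives diffeomorphisms $\psi^j_\lambda$ and horizontal plane fields $E^j_\lambda$. Put $T_0=\mathrm{id}$ and $T_j=\psi^j_\lambda\circ\delta_\lambda\circ T_{j-1}$. Let $C$ denote constants that depend only on the uniform bounds of these families. Clearly $\Jac T_j\ge\lambda^{j(2k+2)}/C$. We claim that $DT_j$ maps each unit vector to a sum
\begin{equation}\label{split}
e+v,\qquad e\in E^j_\lambda,\quad|e|\le C\lambda^{j+1},\quad|v|\le C\lambda^j .
\end{equation}
This is trivial for $j=0$. The map $D\delta_\lambda$ sends such a sum to $\lambda e+\lambda^2\theta(v)Z$ plus a vector of length at most $C\lambda^{j+1}$. The first part lies in $\delta_{\lambda*}E^j_\lambda\oplus\RR Z$ and has length at most $C\lambda^{j+2}$. The claim follows by induction.

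Call a family of plane fields {\em almost integrable} if its Frobenius tensor tends to zero uniformly as $\lambda\to\infty$. This property is preserved by uniformly bounded diffeomorphisms. For horizontal fields it implies that the restriction of $\omega=d\theta$ tends to zero. The family $\delta_{\lambda*}E^{j}_\lambda\oplus\RR Z$ is almost integrable, since its derivatives are $O(1/\lambda)$ and all brackets of left-invariant fields are multiples of $Z$. Therefore $E^{k-1}_\lambda$ is almost integrable.

Fix $\eps=1/(10k)$ and an integer $m$. By the last paragraph we can apply Proposition \ref{gain} $m$ times in succession, starting from $E^{k-1}_\lambda$. We obtain maps
\[\Psi=\delta_{\sigma_m}\circ\varphi_m\circ\delta_{\sigma_{m-1}}\circ\dots\circ\varphi_1\circ\delta_{\sigma_0},\]
where $\sigma_0,\dots,\sigma_{m-1}$ are as large as we like and independent of $\lambda$. Put $\gamma=(1-s^2/2)^m$, and choose $\sigma_m$ so that $\sigma=\sigma_0\cdots\sigma_m$ equals $\lambda/\gamma$. As $\sigma_i\to\infty$, the matrix $\sigma_i^{-2}D\delta_{\sigma_i}$ tends to the projection onto $Z$. So if all the $\sigma_i$ are large,
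\[\|D\Psi\|\le2\gamma\sigma^2,\qquad\|D\Psi|_{E^{k-1}_\lambda}\|\le(1+\eps s^2)^m\sigma,\qquad\Jac\Psi\ge(1-\eps s^2)^m\sigma^{2k+2}.\]
The map $T=\Psi\circ T_{k-1}$ is a perturbed dilation of ratio $\lambda^k/\gamma$. By \eqref{split},
\[\|DT\|\le C(1+\eps s^2)^m\lambda^{k+1}/\gamma,\qquad\Jac T\ge C^{-1}(1-\eps s^2)^m(\lambda^k/\gamma)^{2k+2}.\]
The powers of $\lambda$ cancel in the quotient
\[\frac{(\sup\|DT\|)^{2k}}{\inf\Jac T}\le C\left(\frac{(1+\eps s^2)^{2k}(1-s^2/2)^2}{1-\eps s^2}\right)^m .\]
The number in parentheses is less than $1$, and $C$ does not depend on $m$ or $\lambda$. We choose $m$ large, and then $\lambda$ large.
\end{proof}

\section{Folding hypersurfaces}\label{folding}

In this section $P$ and $W$ are Carnot groups with $\dim W=\dim P+1$. They carry bounded Riemannian metrics $h$ and $g$, and $A$ is any subset of $P$.

\begin{definition}
A map $f$ between Riemannian manifolds is {\em $(K,t)$-thick along $A$} if it is defined and smooth on the open $t/K$-neighborhood of $A$, and there
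\[\|Df\|\le K,\qquad\|\nabla Df\|\le K/t,\qquad d(f(x),f(y))\ge K^{-1}\min\{d(x,y),t\}.\]
\end{definition}

Such a map is also $(K',t')$-thick for $K'\ge K$ and $t'\le t$, and it is $(CK,Ct)$-thick for $C\ge1$. The following convention is essential. Each statement below holds for all $t$ less than a threshold, which may depend on the metrics but not on $f$ or $A$. The constants $K'$ and $\kappa$ depend only on the dimension and on the numbers listed, and {\em not on the metrics}. This is possible because, after rescaling by $1/t$, a bounded metric is as close as we like to a Euclidean one on large balls, in any given $C^r$ norm.

Suppose that the ambient metric shrinks and volumes are divided by $D$. The next proposition says that a thickened hypersurface can be folded so that it keeps its intrinsic size, while its thickness is divided by little more than $D$.

\begin{proposition}\label{fold}
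Given $K$, $\eta$ and $\eps$, there is $K'$ with the following property. Let $g'\le g$ be a bounded metric with $\vol_g\le D\vol_{g'}$ for a constant $D$. Let $f:(P,h)\to(W,g)$ be $(K,t)$-thick along $A$. Then there is a map
\[E:(P\times\RR,h+dr^2)\to(W,g'),\]
which is $(K',tD^{-1-\eps})$-thick along $A\times\{0\}$ and satisfies $d_g(E(x,r),f(x))\le\eta t$ on its domain.
\end{proposition}

We use two standard facts. First, mollify a $(K,t)$-thick map at a small multiple of the scale $t$. This changes it by as little as we like in $C^1$, keeps it thick, and bounds any given finite number of its derivatives at scale $t$. Second, by the tubular neighborhood theorem, the normal exponential map of the mollified hypersurface is a map $P\times\RR\to W$ which is $(K',t)$-thick along $A\times\{0\}$. The constructions below are local. Each of them shrinks the neighborhood of $A$ by a bounded factor, and we absorb this into $K'$.

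The first lemma is one stage of the Nash--Kuiper construction \cite{Na,Ku}. It will be used to reset the constant $K$ to $2$.

\begin{lemma}\label{NK}
Given $K$ and $\eta$, there is $\kappa>0$ such that every map $(P,h)\to(W,g)$ that is $(K,t)$-thick along $A$ is $\eta t$-close to a map $(P,4K^2h)\to(W,g)$ that is $(2,\kappa t)$-thick along $A$.
\end{lemma}

\begin{proof}
Rescale so that $t=1$ and mollify the map $f$. The form $4K^2h-f^*g$ is uniformly positive. So near $A$ it is a sum of terms $a^2d\phi^2$, where $\phi$ is a linear function of norm one in a chart and $a$ is supported in a small ball. The derivatives of $a$, and the number of colors needed for the supports, are bounded in terms of $K$.

Let $\tau\mapsto(\tau+\Gamma_1(s,\tau),\Gamma_2(s,\tau))$ parametrize the graph of $b(s)\sin$ with constant speed $\sqrt{1+s^2}$, starting at the origin. The amplitude $b(s)$, odd in $s$, is chosen so that the $\Gamma_i$ are $2\pi$-periodic in $\tau$. Let $\nabla\phi$ be the gradient for $f^*g$, let $v$ be the unit vector along $Df(\nabla\phi)$, and let $\mathbf n$ be the unit normal. Kuiper's corrugation replaces $f$ by
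\[\exp_f\big(\ell\,|\nabla\phi|^{-1}(\Gamma_1v+\Gamma_2\mathbf n)\big),\qquad\Gamma_i=\Gamma_i(a|\nabla\phi|,\phi/\ell).\]
This adds $a^2d\phi^2+O(\ell)$ to the induced metric. The normal projection of the new map onto the old hypersurface is $O(\ell)$-close to the identity. Its derivative is uniformly invertible, because $1+\partial_\tau\Gamma_1>0$. Hence this projection is bi-Lipschitz, and the new map is again thick.

We treat the colors in turn, each time with $\ell$ small enough. The result is a $(K',1)$-thick map whose induced metric is within ten percent of $4K^2h$. By Taylor's formula it is $(2,\kappa)$-thick for $4K^2h$ when $\kappa$ is small.
\end{proof}

The heart of Proposition \ref{fold} is the case where a single direction is compressed.

\begin{lemma}\label{compress}
Given $K$, $\eta$ and $\eps$, there is $K'$ with the following property. Let $e$ be a bounded $g$-unit vector field, let $\mu$ be a bounded function with $1\le\mu\le\bar\mu$ for a constant $\bar\mu$, and let $g'=g-(1-\mu^{-2})\,g(e,\cdot)^2$. Then every map $f:(P,h)\to(W,g)$ that is $(K,t)$-thick along $A$ is $\eta t$-close, for $g$, to a map $(P,h)\to(W,g')$ that is $(K',t\bar\mu^{-1-\eps})$-thick along $A$.
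\end{lemma}

Compression does harm only where the hypersurface is nearly tangent to $e$. We arrange that these tangencies have high but finite order. The high order keeps the compressed folds from being too sharp. The finite order lets us recover the lost length by a reparametrization.

\begin{proof}
Rescale so that $t=1$. Around each point there are coordinates $(y,z)$ on a large ball in which $e=\partial_z$, the metric $g$ is nearly Euclidean, and $\mu$ is nearly a constant $\mu_0$. By our convention on $t$, we may assume that $g'$ is nearly Euclidean in the coordinates $(y,z/\mu_0)$. Below, $c$ and $C$ are positive constants that depend only on $K$, $\eta$, $\eps$ and the dimension.

Mollify $f$. Let $F$ be a function on $W$ that equals the signed distance to the hypersurface on a $c$-neighborhood of $f(A)$, with sufficiently many derivatives bounded by $C$. In the first two steps we change $F$ by a small amount in $C^1$, keeping its higher derivatives bounded by constants. Near $f(A)$ the zero set $M$ then remains a small normal graph over the original hypersurface. We replace $f$ by the parametrization of this graph, which is $(C,1)$-thick.

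{\it Step 1: finite order.} Cover $W$ by unit balls and color their doubles with colors $1,\dots,J$. For $a=1,\dots,J$ in turn, and each ball of color $a$, add to $F$ the function $\ell_a^{2a-1/2}\chi\sin(z/\ell_a)$. Here $\chi$ equals $1$ on the ball and is supported in its double. For small $\ell_a$ this change is small in $C^{2a-1}$, and it gives $|e^{2a}F|+|e^{2a+1}F|\ge2$ on the ball. So in the end $u=eF$ satisfies
\begin{equation}\label{finite}
\textstyle\sum_{i=1}^{2J}|e^iu|\ge1 .
\end{equation}
Any limit of restrictions of $u$ to unit segments of $e$-orbits therefore has finitely many zeros. By the Arzel\`a--Ascoli theorem, the measure of $\{|u|\le\eps_1\}$ in such a segment tends to zero uniformly as $\eps_1\to0$. In particular each such segment contains the center of a ball of radius $c_1$ on which $|u|\ge c_1$, for a constant $c_1$.

{\it Step 2: high order.} Fix an odd integer $R>1/\eps$. Choose a smooth function $\Phi_1$, vanishing only at $0$, with $\Phi_1(u)=u^R$ near $0$ and $\Phi_1(u)=u$ for $|u|\ge1$. Put $\Phi(u)=\eps_1\Phi_1(u/\eps_1)$. Take a partition of unity $(\chi_i)$ subordinate to balls of radius $c_1/10$. Above each of these balls, at a height between $1$ and $2$, the vertical cylinder through it has a slice of thickness $c_1/10$ on which $|u|\ge c_1$. Let $b_i(z)$ drop from $1$ to $0$ within this slice, and put
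\[G=\sum_ib_i(z)\int_{-\infty}^z\chi_i\cdot(\Phi(u)-u)\,dz,\]
where each term is computed in its own chart. The integrands are $O(\eps_1)$, have gradients at most $C$ independently of $\eps_1$, and vanish where $|u|\ge\eps_1$. By Step 1, $G\to0$ in $C^1$ as $\eps_1\to0$. Moreover $e(F+G)$ equals $\Phi(u)$ plus a term that is $O(\eps_1)$ and is supported where $|u|\ge c_1$.

Fix a small $\eps_1$ and replace $F$ by $F+G$. Now $v=eF$ is the product of $u^R$ and a function that lies between $c$ and $C$ and has gradient at most $C$. In particular $|dv|\le C|v|^{1-1/R}$.

{\it Step 3: the compressed hypersurface.} Put
\[\rho=(v^2+\mu^{-2})^{1/2},\qquad\sigma=\bar\mu^{-1/R},\qquad t'=\sigma/\bar\mu .\]
Since $\rho\ge1/\bar\mu$, we have, with respect to $g$,
\begin{equation}\label{rho}
|dv|+|d\rho|\le C\min\{1,\rho/\sigma\},\qquad|D^2\rho|\le C\bar\mu .
\end{equation}
In the coordinates $(y,z/\mu_0)$ the gradient of $F$ is $(\partial_yF,\mu_0v)$. Near $M$ its length is comparable to $\mu_0\rho$. The Hessian is at most $C(1+\mu_0^2|dv|)\le C\mu_0\rho/t'$. So on a $g'$-ball of radius $ct'$ centered on $M$, the gradient varies by a small fraction of its length, and $M$ is a single graph of small slope. Hence
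\begin{equation}\label{sheet}
\begin{gathered}
\text{points of $M$ at $g'$-distance $r\le ct'$}\\
\text{are joined in $M$ by a path of $g'$-length at most $2r$.}
\end{gathered}
\end{equation}

{\it Step 4: reparametrization.} Let $X=e-v\nabla F/|\nabla F|^2$ be the $g$-orthogonal projection of $e$ onto $M$, and let $\phi_s$ be its flow. Fix a small constant $\ell>0$. For $x\in M$ define $\tau(x)\in[0,\ell]$ and $\Theta(x)$ by
\[a(x,s)=\int_0^s\rho(\phi_{r}x)\,dr,\qquad a(x,\tau(x))=\frac1\ell\int_0^\ell a(x,s)\,ds,\qquad\Theta(x)=\phi_{\tau(x)}(x).\]
Using $a(\phi_rx,s)=a(x,r+s)-a(x,r)$ and differentiating along the flow, we get
\begin{equation}\label{along}
\rho(\Theta x)\,(1+X\tau(x))=a(x,\ell)/\ell\ge c .
\end{equation}
The last inequality follows by compactness. If it failed, we would find in the limit an orbit segment of duration $\ell$ on which $v=0$. Along it $X=e$ and $u=0$, contrary to \eqref{finite}. By \eqref{along}, $\Theta$ is increasing along each orbit, and so it is injective.

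Differentiate the equation defining $\tau$ once and twice, and use \eqref{rho}. With $\rho$ and $d\rho$ evaluated at $\Theta x$, this gives
\[\rho\,|d\tau|\le C,\qquad\rho\,|D^2\tau|\le C\big(\bar\mu+|d\tau|+|d\rho|\,|d\tau|^2\big)\le C/t' .\]
We have $|X|_{g'}\le C\rho$. Since $e$ is constant in our coordinates, the acceleration of the flow is at most $C(|v|+|dv|)\le C\rho/\sigma$. Therefore, as a map from $(M,g)$ to $(W,g')$,
\begin{gather*}
\|D\Theta\|\le C(1+\rho|d\tau|)\le C,\\
\|\nabla D\Theta\|\le C\big(1+|d\tau|+\rho\sigma^{-1}|d\tau|^2+\rho|D^2\tau|\big)\le C/t'.
\end{gather*}

The ratio of the area elements of $g'$ and $g$ on $M$ is $(1-(1-\mu^{-2})|X|_g^2)^{1/2}$, which is comparable to $\rho$. The Jacobian of $\Theta$ for $g$ is comparable to $1+X\tau$. By \eqref{along}, the Jacobian of $\Theta:(M,g)\to(M,g')$ is at least $c$. Hence the inverse of $D\Theta$ is also bounded by $C$.

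Now suppose that $\Theta x$ and $\Theta y$ are at $g'$-distance $r\le ct'$. The path given by \eqref{sheet} lifts through $\Theta$ to a path from $x$ of $g$-length at most $Cr$. This path ends at $y$, because $\Theta$ is injective. Thus $\Theta\circ f$ is $(C,t')$-thick, and $t'\ge\bar\mu^{-1-\eps}$. It is $\eta$-close to the original map if $\ell$ and the earlier changes are small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{fold}]
Replacing $g'$ by $g'/2$ changes only the constants. So we may write $g-g'=\sum_{i=1}^m\alpha_i^2$, where $m=\dim W$ and $(\alpha_i)$ is a bounded coframe with bounded dual frame. We remove the squares one after another, at a rate that keeps the decay of volume steady.

Let $l_i>0$ be the function by which the logarithm of the volume element drops when $\alpha_i^2$ is removed, after $\alpha_1^2,\dots,\alpha_{i-1}^2$. Then $\sum l_i\le\log D$. Fix a large integer $R$, and put
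\[\Delta=(\log D)/R,\qquad s_i=l_1+\dots+l_{i-1}+5i\Delta .\]
Let $H$ be a smooth convex function with $H(s)=\max\{s,0\}$ for $|s|\ge\Delta$. Define
\[p_i(s)=H(s-s_i)-H(s-s_i-l_i),\qquad g_s=g-\sum_i\frac{1-e^{-2p_i(s)}}{1-e^{-2l_i}}\,\alpha_i^2 .\]
The $g_s$ are bounded metrics which decrease with $s$. We have $g_0=g$, and $g_s=g'$ for $s\ge R'\Delta$, where $R'=R+5m+1$. At each point, the $i$-th coefficient changes only for $s$ in the interval $[s_i-\Delta,s_i+l_i+\Delta]$. These intervals are separated by gaps of length $3\Delta$. The logarithm of the volume element has dropped by $\sum p_i(s)$ at time $s$, so it drops at rate at most $1$.

For each $s$ choose a bounded covector field $\alpha$, with norm bounded below, that equals $\alpha_i$ wherever $[s,s+\Delta]$ meets the $i$-th interval. We can do this by interpolating between $\alpha_i$ and $\alpha_{i+1}$ in the gaps. Then $g_s-g_{s+\Delta}$ is a non-negative multiple of $\alpha^2$. So the pair $(g_s,g_{s+\Delta})$ has the form of Lemma \ref{compress}, with $\bar\mu=e^\Delta$.

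Apply that lemma $R'$ times, with $\eta/(2R')$ and $1/R$ in place of $\eta$ and $\eps$. The final scale is $t\exp(-R'\Delta(1+1/R))$, which is at least $tD^{-1-\eps}$ if $R$ is large in terms of $m$ and $\eps$. The step that starts at $g_{j\Delta}$ moves points by at most $\eta te^{-j\Delta}/(2R')$ in that metric, and $g\le e^{2j\Delta}g_{j\Delta}$. So the total displacement for $g$ is at most $\eta t/2$.

Finally, mollify the resulting hypersurface and let $E$ be its normal exponential map for $g'$. Since $g\le D^2g'$, this adds at most $\eta t/2$ to the displacement if $K'$ is large.
\end{proof}

\section{Snowflake embeddings of Carnot groups}\label{iteration}

In this section we prove the following criterion.

\begin{theorem}\label{criterion}
Let $N$ be a Carnot group of homogeneous dimension $Q$, and let $N'$ be a Carnot group of dimension $m$. Let $T$ be a perturbed dilation of $N'$ of ratio $\lambda>1$, with $\|DT\|\le L$ and $\Jac T\ge J$. Suppose that $\Lambda$ is a number with
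\[L<\Lambda,\qquad\Lambda^Q<J,\qquad L^{m-1}<J.\]
Then there is a snowflake embedding $(N,d_c)\to(N',d_c)$ of exponent $\log\lambda/\log\Lambda$.
\end{theorem}

We first fix notation. Since $L^{m-1}<J\le L^m$, we have $L>1$, and $T$ expands lengths by at least $J/L^{m-1}>1$. Also $n=\dim N\le Q<m$, so the codimension $c=m-n$ is positive. Choose $\Lambda_0\in(L,\Lambda)$ and $\eps>0$ such that
\begin{equation}\label{slack}
\Lambda_0^{m-1+3\eps}\le J,\qquad\Lambda^Q\Lambda_0^{3c\eps}\le J .
\end{equation}
We may replace $T$ by a power, and $\lambda,L,J,\Lambda,\Lambda_0$ by the same power. This changes neither $\eps$ nor the exponent. Let $h$ and $g$ be the Riemannian metrics of $N$ and $N'$. We regard $N$ as a subset of $P=N\times\RR^{c-1}$. A metric on $N$ is extended to products with Euclidean spaces as a product metric, and keeps its name.

\begin{lemma}\label{step}
After $T$ is replaced by a sufficiently high power, the following holds for all small $t$. If $A\subset N$ and $f:P\to N'$ is $(2,t)$-thick along $A$, then there is a map $f_+:P\to N'$ which is $(2,t)$-thick along $\delta_\Lambda A$ and satisfies
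\[d\big(T^{-1}f_+(\delta_\Lambda x),f(x)\big)\le t/20\qquad\text{for all }x\in A.\]
\end{lemma}

\begin{proof}
Put $h_1=\Lambda_0^{-2}\delta_\Lambda^*h$ on $N$, and $g_1=\Lambda_0^{-2}T^*g$. It suffices to find a map $f':(P,h_1)\to(N',g_1)$ that is $(2,t/\Lambda_0)$-thick along $A$ and $t/20$-close to $f$ on $A$, for $g$. Indeed, we can then take $f_+(\delta_\Lambda x,\Lambda_0r)=Tf'(x,r)$.

Let $\eta=1/(40(c+1))$, and let $K_0$ be the constant that Proposition \ref{fold} gives for $4$, $\eta$ and $\eps$, in dimensions up to $m$. Let $K$ be a constant, determined below, that depends only on $K_0$ and $m$. Put
\[g'=4K^2g_1,\qquad D_0=\Lambda_0^m/J,\qquad D=\Lambda_0^{1-3\eps}.\]
For a high power of $T$ we have $2KL\le\Lambda_0$, so $g'\le g$. Also $\vol_g\le D_0\vol_{g'}$, and $D_0\le D$ by \eqref{slack}.

The map $f$ is $(4,t)$-thick along the $t/4$-neighborhood $A'$ of $A$ in $P$. Proposition \ref{fold} gives a map
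\[E_0:(N\times\RR^c,h)\to(N',g'),\]
which is $(K_0,t_0)$-thick along $A'\times\{0\}$, where $t_0=tD_0^{-1-\eps}$. This accounts for the change of metric in the target. It uses only part of the room in the last normal direction.

We use the remaining room to change the metric of the source. We have $h_1\ge h$, and by \eqref{slack} the ratio of their volumes is $\Lambda^Q/\Lambda_0^n\le D^c/D_0$. So there are left-invariant metrics $h=h^0\le h^1\le\dots\le h^c=h_1$ on $N$ with $\vol_{h^i}\le D_i\vol_{h^{i-1}}$, where $D_i=D$ for $1\le i<c$ and $D_c=D/D_0$. Put $t_i=t$ for $1\le i<c$ and $t_c=t_0/K_0$. Apply Proposition \ref{fold} at scale $t_i$ to the isometric inclusion $(N,h^i)\to(N\times\RR,h^i)$, with $h^{i-1}$ as the smaller metric. We get maps
\[E_i:(N\times\RR,h^i)\to(N\times\RR,h^{i-1}),\]
which are $(K_0,t_iD_i^{-1-\eps})$-thick along $N\times\{0\}$, and such that $E_i(x,r)$ is $\eta t_i$-close to $(x,0)$.

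Let $E_i$ act on $N\times\RR^c$ through $N$ and the $i$-th real coordinate. Put $t'=tD^{-1-\eps}$. The composition $E_1\circ\dots\circ E_c$ sends a neighborhood of $A\times\{0\}$ of size comparable to $t'$ into the domain of $E_0$. Each of $E_0,\dots,E_c$ is thick at a scale of at least $t'/K_0$. Hence the restriction of $E_0\circ E_1\circ\dots\circ E_c$ to $P\times\{0\}$ is a map $(P,h_1)\to(N',g')$ that is $(K,t')$-thick along $A$, where $K$ depends only on $K_0$ and $m$. This is our choice of $K$. There is no circularity, because $K_0$ does not depend on the metrics.

Apply Lemma \ref{NK} to this map, and divide both metrics by $4K^2$. We obtain a map $f':(P,h_1)\to(N',g_1)$ that is $(2,\kappa t'/(2K))$-thick along $A$. Since $t'\ge t\Lambda_0^{-1+2\eps}$, we have $\kappa t'/(2K)\ge t/\Lambda_0$ for a high power of $T$.

It remains to add up the displacements on $A$, measured with $g$. The maps $E_1,\dots,E_c$ contribute at most $2c\eta t$, since $\|Df\|\le2$. The map $E_0$ contributes at most $\eta t$, and Lemma \ref{NK} at most $D_0\eta t'\le\eta t$. The sum is $t/20$.
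\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Pass to a power of $T$ as in Lemma \ref{step} which expands lengths by at least $2$. Fix a small $t<1$ such that, in addition, $d_c(x,y)\ge1$ implies $d(x,y)\ge t$ in $N$. Let $A_0\subset N$ be the Riemannian ball of radius $t$ about the identity. An isometric linear map in exponential coordinates gives a map $f_0:P\to N'$ that is $(2,t)$-thick along $A_0$. Lemma \ref{step} then produces maps $f_i$ that are $(2,t)$-thick along $A_i=\delta_\Lambda^iA_0$. The limits
\[u_i=\lim_{j\to\infty}T^{-j}\circ f_{i+j}\circ\delta_\Lambda^j:A_i\to N'\]
exist, are $t/10$-close to $f_i$, and satisfy $T\circ u_i=u_{i+1}\circ\delta_\Lambda$.

We pass from $T$ to the true dilation as in \cite{Sh}. Since $d_c(Tp,\delta_\lambda p)$ is bounded, the maps $\delta_\lambda^{-j}\circ T^j$ converge uniformly for $d_c$ to a map $\Upsilon$. It satisfies $\Upsilon\circ T=\delta_\lambda\circ\Upsilon$ and $d_c(\Upsilon p,p)\le C_0$ for some $C_0$. Let $B\subset N$ be the $d_c$-ball of radius $t/3$ about the identity, and put $F=\Upsilon\circ u_0$ on $B$. Then
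\[\delta_\lambda^i\circ F=\Upsilon\circ u_i\circ\delta^i_\Lambda .\]

Given $x\ne y$ in $B$, choose $i\ge0$ such that $x'=\delta_\Lambda^ix$ and $y'=\delta_\Lambda^iy$ satisfy $1\le d_c(x',y')<\Lambda$. A $d_c$-geodesic from $x'$ to $y'$ stays in $A_i$, so $d(f_ix',f_iy')\le2\Lambda$. Hence $d_c(\Upsilon u_ix',\Upsilon u_iy')$ is bounded above by a constant.

On the other hand, $d(x',y')\ge t$, so thickness gives $d(u_ix',u_iy')\ge t/2-t/5>t/4$. Fix $j$ with $2^jt/4\ge2C_0+1$. The images of $u_ix'$ and $u_iy'$ under $T^j$ are at distance at least $2C_0+1$. Therefore $d_c(\Upsilon u_ix',\Upsilon u_iy')\ge\lambda^{-j}$.

We have shown that $d_c(Fx,Fy)$ is comparable to $\lambda^{-i}$, and hence to $d_c(x,y)^\alpha$ with $\alpha=\log\lambda/\log\Lambda$. The maps $\delta_\lambda^i\circ F\circ\delta_\Lambda^{-i}$ satisfy the same inequalities on balls that exhaust $N$. We normalize them by left translations so that they fix the identity. By the Arzel\`a--Ascoli theorem, a subsequence converges to a snowflake embedding of $N$.
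\end{proof}

\begin{proof}[Proof of Theorem \ref{snow}]
Let $N'=\He_k$, so that $m-1=2k$. Theorem \ref{Tthm} gives a perturbed dilation with $L^{2k}<J$. Choose $\Lambda>L$ with $\Lambda^{2k}<J$. Since $Q\le2k$, Theorem \ref{criterion} applies.
\end{proof}

\section{Embeddings of symmetric spaces}

We recall some standard facts; see \cite{BS,BuS,MT}. A rank one space $X$ has horospherical coordinates $N\times\RR$, where $N$ is a Carnot group of dimension $\dim X-1$ and homogeneous dimension $Q(X)$. After normalizing the metric,
\begin{equation}\label{dist}
d_X\big((x,s),(x',s')\big)=2\log\big(d_c(x,x')+e^{s}+e^{s'}\big)-s-s'+O(1).
\end{equation}
A quasi-isometric embedding between rank one spaces induces an embedding of their boundary spheres. After composing with an isometry, this restricts to a quasisymmetric embedding of the Carnot groups. Every quasisymmetric image of $N$ has Hausdorff dimension at least $Q(X)$ \cite{P1}. Finally, a porous subset of an Ahlfors $Q$-regular space has Hausdorff dimension less than $Q$ \cite[Lemma 3.12]{BHR}.

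\begin{proof}[Proof of Theorem \ref{main}]
Put $k=n-1$, so that $\dim Y=Q(Y)=2k+2$. Suppose first that $\dim X<\dim Y$ and $Q(X)<Q(Y)$. If $X$ is real hyperbolic, then $Q(X)=\dim X-1\le2k$. Otherwise $Q(X)$ is even, and again $Q(X)\le2k$. Theorem \ref{snow} gives a snowflake embedding $F:N\to\He_k$ of some exponent $\alpha$. By \eqref{dist}, the map $(x,s)\mapsto(F(x),\alpha s)$ multiplies distances by $\alpha$, up to a bounded error.

Conversely, suppose that $X$ embeds quasi-isometrically into $Y$. Invariance of domain on the boundary gives $\dim X\le\dim Y$. If the dimensions are equal, then the boundary map is onto. In that case the embedding is a quasi-isometry, and $X=Y$ up to scale by \cite{Mo}.

Now let $\dim X<\dim Y$, and let $F:N\to\He_k$ be the induced quasisymmetric embedding. We claim that $F(N)$ is porous. If not, there are balls $B(F(x_i),r_i)$ contained in the $r_i/i$-neighborhood of $F(N)$. Choose $y_i$ with $d_c(F(x_i),F(y_i))=r_i$. Translate and dilate both groups so that $x_i$ and $F(x_i)$ become the identity, and $y_i$ and $F(y_i)$ lie on the unit spheres. The resulting maps are uniformly quasisymmetric. So a subsequence converges locally uniformly to a quasisymmetric embedding, and the preimages of a fixed ball are uniformly bounded. The image of the limit therefore contains the unit ball of $\He_k$. This is impossible, since $\dim N<\dim\He_k$. Hence $F(N)$ is porous, and
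\[Q(X)\le\dim_{\mathrm{Haus}}F(N)<Q(Y).\]

The explicit list follows from the values $Q(X)=m-1$, $2m$, $4m+2$ and $22$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{products}]
A product of quasi-isometric embeddings is a quasi-isometric embedding, so the condition is sufficient. For the converse we may assume $r\ge2$. By \cite[Theorem 1.2]{Ng}, if $X$ embeds quasi-isometrically into a product of irreducible spaces $Y_i$ of the same total rank, then $X$ is a product of spaces $X_i$, where $X_i$ has the rank of $Y_i$ and embeds quasi-isometrically into it. Here every $Y_i$ has rank one, and we apply Theorem \ref{main} to each factor.
\end{proof}

\begin{remark}\label{final}
We close with some consequences of the proofs.
\begin{enumerate}
\item Uniform lattices are quasi-isometric to their symmetric spaces, so Theorem \ref{main} and Corollary \ref{products} hold for them as well. For example, every uniform lattice in $\mathrm{SO}(2n-1,1)$ embeds quasi-isometrically into every uniform lattice in $\mathrm{SU}(n,1)$.
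\item By Theorem \ref{snow}, $\mathbb Z^{2k}$ embeds coarsely into the integer Heisenberg group of dimension $2k+1$, whose abelian subgroups have rank at most $k+1$.
\item The exponent of a snowflake embedding $\RR^{2k}\to\He_k$ satisfies $\frac k{k+1}<\alpha\le\frac{k+1}{k+2}$. The lower bound comes from porosity, and the upper bound is Gromov's \cite{Gr}. So our embeddings exceed the bound $\frac12$ that has been conjectured for H\"older embeddings of $(k+1)$-balls into $\He_k$; see \cite{LZ,Sc} for that conjecture.
\item Theorem \ref{criterion} also applies to homotheties of Euclidean space. The proof of Theorem \ref{main} then gives the same criterion for real hyperbolic targets.
\end{enumerate}
\end{remark}

\end{document}
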